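\documentclass[12pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\def\cc{{\curvearrowright}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\E{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cF{{\mathcal F}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Property (T) and the Furstenberg Entropy of Stationary Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  Bowen, Hartman and Tamuz proved that a countable group without
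  property (T) has ergodic, properly nonsingular actions of
  arbitrarily small Furstenberg entropy. We show that, under a moment
  condition, these actions can be chosen stationary, with entropies
  filling an interval, whenever some non-amenable representation has
  an unbounded cocycle. We also construct a finitely generated
  amenable group on which every generating measure with finite second
  moment has a non-trivial Poisson boundary and a stationary entropy
  gap. This answers a question of the same authors.
\end{abstract}

\section{Introduction}

Let $G$ be a countable group and let $\mu$ be a {\em generating}
measure, that is, a probability measure on $G$ whose support lies in
no proper subsemigroup. The {\em Furstenberg entropy}~\cite{Fu63} of a
nonsingular action $G\cc(X,\eta)$ on a probability space is
$$h_\mu(X,\eta)=\sum_{g\in G}\mu(g)\int_X\log\frac{dg_*\eta}{d\eta}(gx)~d\eta(x).$$
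It vanishes exactly when $\eta$ is invariant. The action is {\em
properly nonsingular} if the class of $\eta$ contains no invariant
probability measure, and {\em $\mu$-stationary} if
$\sum_g\mu(g)g_*\eta=\eta$. A stationary action of positive entropy is
properly nonsingular: its density with respect to an invariant
probability measure would be an average of its own translates, and
hence invariant, by strict concavity of the square root.

Nevo~\cite{Ne03} proved that property (T) keeps the entropies of
ergodic, properly nonsingular actions away from zero, and Bowen,
Hartman and Tamuz~\cite{BHT} proved the converse. Their theorem does
not provide stationary actions. Write $\Ent(G,\mu)$ for the set of
entropies of ergodic $\mu$-stationary actions, and say that $(G,\mu)$
has a {\em stationary entropy gap} if $0$ is isolated in this set.
They asked which pairs have such a gap, and in particular whether an
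amenable group can have one. Here one should require a non-trivial
Poisson boundary, since otherwise $\Ent(G,\mu)=\{0\}$.

A {\em cocycle} for an orthogonal representation $\pi$ on a real
Hilbert space $\cH$ is a map $b:G\to\cH$ with
$b(gg')=b(g)+\pi(g)b(g')$. By the Delorme--Guichardet
theorem~\cite{BHV}, $G$ fails to have property (T) if and only if it
has an unbounded cocycle. Following Bekka~\cite{Be90}, call $\pi$ {\em
non-amenable} if $\pi\otimes\pi$ does not have almost invariant
vectors. For such representations we obtain a stationary version of
the theorem of~\cite{BHT}.

\begin{maintheorem}\label{thm:cocycle}
  Let $b$ be an unbounded cocycle for a non-amenable representation of
  a countable group $G$, and let $\mu$ be a generating measure with
  $\sum_g\mu(g)\|b(g)\|^2<\infty$. Then $\Ent(G,\mu)$ contains
  $[0,\epsilon]$ for some $\epsilon>0$.
\end{maintheorem}

If $G$ is finitely generated, with word length $|\cdot|$, then the
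condition on $\mu$ holds whenever $\mu$ has {\em finite second
moment}, $\sum_g\mu(g)|g|^2<\infty$. Every group with positive first
$\ell^2$-Betti number has a cocycle as in the theorem, with $\pi$ the
regular representation~\cite{PT}. Some of these groups are
simple~\cite{OT}. In geometric situations the method determines
$\Ent(G,\mu)$ completely.

\begin{maintheorem}\label{thm:hyperbolic}
  Let $G$ be a non-elementary discrete group of isometries of a real
  or complex hyperbolic space with base point $o$, and let $\mu$ be a
  generating measure with $\sum_g\mu(g)d(o,go)<\infty$. Then
  $\Ent(G,\mu)=[0,h]$, where $h$ is the entropy of the Poisson
  boundary.
\end{maintheorem}

Together with Nevo's theorem, this shows that a lattice in a
non-compact, connected, center-free simple Lie group has property (T)
if and only if some (equivalently, every) finitely supported
generating measure has a stationary entropy gap.

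Our last theorem answers the question about amenable groups. It also
shows that the hypothesis on the representation cannot be removed from
Theorem~\ref{thm:cocycle}, and that the existence of a stationary gap,
unlike that of a nonsingular one, depends on the measure.

\begin{maintheorem}\label{thm:amenable}
  There is a finitely generated amenable group $G$ such that, for
  every generating measure $\mu$ with finite second moment, $(G,\mu)$
  has a non-trivial Poisson boundary and a stationary entropy gap.

  Moreover, $G$ has a subgroup $G^+$ of index two, with a surjection
  $\theta:G^+\to\Z$, such that a generating measure $\mu$ on $G^+$
  with finite second moment has a stationary entropy gap if and only
  if $\sum_g\mu(g)\theta(g)=0$.
\end{maintheorem}

The first two theorems come from one construction. A cocycle defines a
boundary, consisting of functions on $G$, and also an invariant
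Gaussian random function. In Section~\ref{sec:noise} we add the two,
and show that the entropy of the sum decreases continuously to zero as
the noise grows. In Section~\ref{sec:cocycle} we check that this
boundary exists and is non-trivial when $\pi$ is non-amenable.

For Theorem~\ref{thm:amenable} we replace property (T) by expansion in
a chain of finite subgroups. Section~\ref{sec:finite} shows that, in
the presence of expansion, a measure that is spread out along several
finite subgroups is spread out along a larger one. In the group built
in Section~\ref{sec:group}, a few random conjugates of each subgroup
of the chain expand the next. Small entropy makes $\eta$ spread out
along one subgroup, and stationarity supplies the conjugates. So the
property climbs the chain, and this forces the entropy to vanish
(Section~\ref{sec:centered}). Measures with drift are treated in
Section~\ref{sec:drift}, and the theorems are deduced in
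Section~\ref{sec:proof}.

\subsection{Related literature}
\subsubsection{Nonsingular actions}
Danilenko~\cite{Da17} sharpened~\cite{BHT}: without property (T),
every positive number is the entropy of a free ergodic action of type
III$_1$. For locally compact groups see Arano, Isono and
Marrakchi~\cite{AIM} and Danilenko, Kosloff and Roy~\cite{DKR}. These
results do not concern stationary measures. The nonsingular Gaussian
actions that~\cite{AIM} attaches to cocycles are the starting point of
Section~\ref{sec:noise}, and non-amenable representations appear there
in connection with strong ergodicity.

\subsubsection{Stationary actions}
Bowen~\cite{Bo14} proved that $\Ent(G,\mu)$ is a full interval for the
simple random walk on a free group. This was extended by Hartman and
Yadin~\cite{HY}, by Ron-George and Yadin~\cite{RY}, and by Brieussel
and Zheng~\cite{BZ23}. The last paper covers measures of finite
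entropy and finite logarithmic moment on free groups, and also
determines $\Ent(G,\mu)$ for lattices in $\SL_d(\R)$ with
discretization measures. Hartman and Tamuz~\cite{HT} ruled out a gap
for virtually free groups, their extensions, and some lamplighter
groups. All of these works use Poisson bundles over random subgroups
(see also~\cite{BO}), which play no role here. A group without
property (T) that has a stationary gap for a suitable measure appears
in~\cite[Proposition 7.5]{BHT2}; the amenable case was left open
in~\cite{BHT}.

We do not obtain a characterization of all pairs with a stationary
gap. Nor do we know whether the moment condition can be removed from
the first part of Theorem~\ref{thm:amenable}.

\subsubsection{Sources of the methods}
Studying a harmonic cocycle through $\pi\otimes\pi$ is an idea used by
Erschler and Ozawa~\cite{EO}. Our expansion estimate, proved in
Appendix~\ref{sec:appendix}, follows the method of Sarnak and
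Xue~\cite{SX} and Gamburd~\cite{Ga02}. The group of
Theorem~\ref{thm:amenable} is a subgroup of an unrestricted wreath
product, in the tradition of~\cite{NN}; expanders were used as lamp
groups in~\cite{BZ21}. The proof that its boundary is non-trivial
recovers earlier positions of the walk from later ones, as
in~\cite{FHTV,EK}.

\section{Entropy for noisy boundaries}\label{sec:noise}

Throughout, $g_1,g_2,\ldots$ are independent with law $\mu$, and
$w_n=g_1\cdots g_n$. We write $I(\cdot\,;\cdot)$ for mutual
information, and use its chain rule, the data processing
inequality~\cite{Gr11}, and its lower semicontinuity under convergence
in law~\cite{Po75}. If $\eta$ is stationary and $x$ has law $\eta$ and
is independent of $g_1$, then
\begin{equation}\label{eq:information}
  h_\mu(X,\eta)=I(g_1;g_1x).
\end{equation}

Let $Z$ be the space of functions $z:G\to\R$ with $z(e)=0$, with the
topology of pointwise convergence and the continuous linear action
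$(gz)(x)=z(g^{-1}x)-z(g^{-1})$. Given a cocycle $b$, put
$\psi(x)=\|b(x)\|^2$. Then $\psi\in Z$, and
\begin{equation}\label{eq:psi}
  (g\psi)(x)=\psi(x)-2\langle b(g),b(x)\rangle .
\end{equation}

\begin{prop}\label{prop:noise}
  Suppose that $\E\psi(w_n)\le\sigma n$ for some $\sigma$ and all $n$,
  and that $w_n\psi$ converges almost surely to a random element $F$
  of $Z$. Then the law $\nu$ of $F$ is stationary, and
  $[0,h_\mu(Z,\nu)]\subseteq\Ent(G,\mu)$.
\end{prop}

\begin{proof}
  We have $F=w_nF^{(n)}$, where $F^{(n)}$ is a copy of $F$ determined
  by $g_{n+1},g_{n+2},\ldots$. In particular $\nu$ is stationary. Let
  $\xi\in Z$ be a centered Gaussian process with covariance $\langle
  b(x),b(y)\rangle$, independent of the walk. Its law $\gamma$ is
  $G$-invariant. For $0<\beta\le\infty$ put
  $$Y_\beta=F+\beta^{-1/2}\xi,$$
  and put $Y_0=0$. The law $\eta_\beta$ of $Y_\beta$ is stationary,
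  and by~\eqref{eq:information} its entropy is
  $h(\beta)=I(g_1;Y_\beta)$.

  We first show that $\eta_\beta$ is ergodic. We may assume that
  $b(G)$ spans a dense subspace of $\cH$. Fix $g,x\in G$, and $r$ with
  $\mu^r(g)>0$. By~\eqref{eq:psi}, $\langle
  b(w_{n+r})-b(w_n),b(x)\rangle\to0$ almost surely. This quantity
  equals $\langle\pi(w_n)b(g),b(x)\rangle$ on the event $g_{n+1}\cdots
  g_{n+r}=g$, which is independent of $w_n$ and has probability
  $\mu^r(g)$. Hence every matrix coefficient of $\pi(w_n)$ tends to
  zero in probability. So $\pi$ has no non-zero finite dimensional
  subrepresentation, and therefore the Gaussian action
  $G\cc(Z,\gamma)$ is ergodic~\cite[Chapter 2]{KL}.

  Let $f$ be a bounded invariant function on $(Z\times
  Z,\nu\times\gamma)$, and let $\phi(z')=\int f(z,z')\,d\nu(z)$.
  Stationarity gives $\sum_g\mu(g)\,\phi\circ g^{-1}=\phi$. By strict
  convexity of $L^2(\gamma)$, $\phi$ is invariant, and so constant.
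  Since $\E[f(F,\xi)\mid g_1,\ldots,g_n,\xi]=\phi(w_n^{-1}\xi)$,
  martingale convergence shows that $f$ is constant. Thus
  $\nu\times\gamma$ is ergodic, and so is its factor $\eta_\beta$.

  Adding independent noise cannot increase information, so $h$ is
  non-decreasing on $[0,\infty]$. By lower semicontinuity,
  $h(\beta)\to h(\infty)=h_\mu(Z,\nu)$ as $\beta\to\infty$. As
  $h(0)=0$, the proposition will follow from the intermediate value
  theorem once we prove that
  \begin{equation}\label{eq:lipschitz}
    h(\beta+\delta)\le h(\beta)+2\sigma\delta
    \qquad(0\le\beta<\infty,\ 0<\delta<\infty).
  \end{equation}

  Let $\xi'$ be an independent copy of $\xi$, and put
  $V_n=w_n\psi+\delta^{-1/2}\xi'$. By~\eqref{eq:psi} and the
  Cameron--Martin formula, the law of $V_n$ given $w_n$ has relative
  entropy $2\delta\psi(w_n)$ with respect to the law of $V_0$. Hence
  $I(w_n;V_n)\le2\delta\sigma n$. Given $w_n$, the variable $V_n$ is
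  independent of $(g_1,\ldots,g_n,Y_\beta)$, and so
  $$I(g_1,\ldots,g_n;V_n\mid Y_\beta)\le I(w_n;V_n)\le2\delta\sigma n.$$
  Conditionally on $g_1,\ldots,g_{s-1}$, the triple
  $(g_s,w_{s-1}^{-1}Y_\beta,w_{s-1}^{-1}V_n)$ is distributed as
  $(g_1,Y_\beta,V_{n-s+1})$. By the chain rule, the left hand side
  therefore equals $\sum_{s=1}^nI(g_1;V_s\mid Y_\beta)$. Thus
  $\liminf_sI(g_1;V_s\mid Y_\beta)\le2\delta\sigma$. Since $V_s\to
  V=F+\delta^{-1/2}\xi'$, we get
  $$I(g_1;Y_\beta,V)\le\liminf_sI(g_1;Y_\beta,V_s)\le h(\beta)+2\delta\sigma.$$
  Finally, $(\beta Y_\beta+\delta V)/(\beta+\delta)$ has the same
  joint law with $g_1$ as $Y_{\beta+\delta}$. This
  proves~\eqref{eq:lipschitz}.
\end{proof}

\section{Non-amenable representations and cocycles}\label{sec:cocycle}

\begin{prop}\label{prop:harmonic}
  In the setting of Theorem~\ref{thm:cocycle}, there is a cocycle that
  satisfies the hypotheses of Proposition~\ref{prop:noise} and for
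  which $\nu$ is not invariant.
\end{prop}

\begin{proof}
  Let $\rho$ be $\pi$ or $\pi\otimes\pi$, and let
  $\rho(\mu)=\sum_g\mu(g)\rho(g)$. Neither representation has almost
  invariant vectors. Since $\mu$ is generating, there is $c>0$ such
  that
  $$\langle v-\rho(\mu)v,v\rangle=\tfrac12\sum_g\mu(g)\|\rho(g)v-v\|^2\ge c\|v\|^2$$
  for all $v$. So $1-\rho(\mu)$ is invertible. Replace $b(g)$ by
  $b(g)+\pi(g)v-v$, where $v=(1-\pi(\mu))^{-1}\E b(g_1)$. The new
  cocycle is still unbounded, and it has $\E b(g_1)=0$ and
  $\sigma:=\E\|b(g_1)\|^2<\infty$.

  Now $b(w_n)$ is a martingale with increments $\pi(w_{n-1})b(g_n)$,
  so $\E\psi(w_n)=\sigma n$. Put $Q=(\pi\otimes\pi)(\mu)$ and
  $\Theta=\E[b(g_1)\otimes b(g_1)]$. For $u\in\cH$,
  $$\E\langle b(w_n),u\rangle^2=\sum_{s=0}^{n-1}\langle Q^s\Theta,u\otimes u\rangle
  =\langle(1-Q^n)(1-Q)^{-1}\Theta,u\otimes u\rangle,$$
  which is bounded in $n$. By~\eqref{eq:psi}, each coordinate of
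  $w_n\psi$ converges almost surely and in $L^2$, and the limit $F$
  has mean $\psi$. If $\nu$ were invariant then its mean would be
  fixed by $G$, and~\eqref{eq:psi} would give $b=0$.
\end{proof}

\section{The case of finite groups}\label{sec:finite}

For a finite group $K$ with a unitary representation, $P_K$ denotes
the projection onto the invariant vectors. For a nonsingular action
$K\cc(X,\eta)$, put
$$\eta_K=\frac1{|K|}\sum_{k\in K}k_*\eta,\qquad D_K=\log\frac{d\eta}{d\eta_K}.$$
An upper bound on $D_K$ says that $\eta$ is spread out along the
$K$-orbits.

\begin{lem}\label{lem:density}
  Let $K_1,\ldots,K_8$ and $\Gamma$ be subgroups of a finite group
  $W$, and let $L\ge3$. Suppose that $\|P_{K_8}\cdots
  P_{K_1}(1-P_\Gamma)\|\le e^{-27L}$ in every unitary representation
  of $W$. Then for every nonsingular action $W\cc(X,\eta)$,
  $$\eta\big(\{x:\ \max_aD_{K_a}(x)\le L,\ D_\Gamma(x)>54L\}\big)\le e^{-L}.$$
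\end{lem}

\begin{proof}
  We work in $L^2(X,\eta_W)$, where $P_K$ is averaging over $K$. With
  $\rho=d\eta/d\eta_W$ we have $D_K=\log(\rho/P_K\rho)$. Let $B_0$ be
  the set in the statement, and suppose that $\beta=\eta(B_0)>e^{-L}$.
  For $1\le a\le8$, let $B_a$ be the set of points of $B_{a-1}$ at
  which
  $$P_{K_a}(\rho1_{B_{a-1}})\ge\tfrac\beta{16}P_{K_a}\rho.$$
  This inequality fails on a $K_a$-invariant set, and integrating over
  that set gives $\eta(B_{a-1}\setminus B_a)\le\beta/16$. Hence
  $\eta(B_8)\ge\beta/2$.

  Let $f_a=\sqrt\rho\,1_{B_a}$. Since $\rho\le e^LP_{K_a}\rho$ on
  $B_0$,
  $$P_{K_a}f_{a-1}\ge\frac{P_{K_a}(\rho1_{B_{a-1}})}{\sqrt{e^LP_{K_a}\rho}}
  \ge\frac\beta{16}e^{-L}f_a\ge e^{-3L}f_a.$$
  So $\langle P_{K_8}\cdots P_{K_1}f_0,f_0\rangle\ge
  e^{-24L}\beta/2\ge e^{-26L}$. On the other hand $f_0\le
  e^{-27L}\rho/\sqrt{P_\Gamma\rho}$, and so $\|P_\Gamma f_0\|\le
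  e^{-27L}$. The same inner product is therefore at most $2e^{-27L}$,
  a contradiction.
\end{proof}

The next lemma is our source of expansion. It is proved in
Appendix~\ref{sec:appendix}.

\begin{lem}\label{lem:angle}
  Let $k$ be a finite field of odd order $q$, and let $k'$ be a finite
  extension of degree at least $6$. Let $\zeta_1,\ldots,\zeta_r$,
  $r\ge1$, be generators of $k'$ over $k$, no two of them conjugate
  over $k$. Define $u,v:k\to\SL_2(k')^r$ by
  $$u(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix}_{i\le r},\qquad
  v(a)=\begin{pmatrix}1&0\\a\zeta_i&1\end{pmatrix}_{i\le r}.$$
  Let $\pi$ be an irreducible unitary representation of $\SL_2(k')^r$
  that is non-trivial on every factor, and let $\chi,\chi'$ be
  additive characters of $k$. Then the projections
  $$P=\frac1q\sum_{a\in k}\chi(a)\pi(u(a)),\qquad Q=\frac1q\sum_{a\in k}\chi'(a)\pi(v(a))$$
  satisfy $\|PQ\|\le10q^{-1/12}$.
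\end{lem}

\section{An amenable group}\label{sec:group}

Fix the following parameters, for $j\ge0$:
\begin{gather*}
  n_0=25,\qquad n_{j+1}=n_j^{10},\qquad 2m_j+1=n_j^9-2n_j^4,\\
  R_j=\tfrac12(2m_j+1)n_j=\tfrac12n_{j+1}-n_j^5,\qquad s_j=2^{n_j^2}.
\end{gather*}
We will choose finite fields $k_0\subset k_1\subset\cdots$ of odd
characteristic, with $|k_j|\ge\exp(n_j^6)$ and $[k_{j+1}:k_j]\ge6$,
together with matrices $c_{j,i}\in\GL_2(k_{j+1})$ for $|i|\le m_j$.

Suppose that $k_j$ has been chosen. Let $\mathbf c_0=1$, and let
$\mathbf c_i$, $0<|i|\le m_j$, be $2\times2$ matrices whose entries
are independent indeterminates. A {\em word} of length $\ell$ is a
product of $\ell$ matrices of the form $\mathbf c_ia\mathbf c_i^{-1}$
with $a\in\SL_2(k_j)$. For $i\ne i'$, let $\Xi_{i,i'}$ be the finite
set of non-zero rational functions of the form
$$-z_{21}^2/\det z,\qquad z=\mathbf c_i^{-1}w\,\mathbf c_{i'}a,$$
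where $w$ is a word of length at most $2n_j^4$ and $a\in\SL_2(k_j)$.

\begin{lem}\label{lem:generic}
  There are arbitrarily large finite extensions $k_{j+1}$ of $k_j$,
  and matrices $c_i=c_{j,i}\in\GL_2(k_{j+1})$ with $c_0=1$, such that
  the following hold.
  \begin{enumerate}
  \item For $\zeta\in\Xi_{i,i'}$, the value $\zeta(c)$ generates
    $k_{j+1}$ over $k_j$. If $\zeta'\in\Xi_{l,l'}$ and
    $\{i,i'\}\ne\{l,l'\}$, then $\zeta(c)$ and $\zeta'(c)$ are not
    conjugate over $k_j$.
  \item In the free product of the groups $c_i\PSL_2(k_j)c_i^{-1}$, no
    non-trivial element with at most $2s_{j+1}^5+2$ syllables has
    trivial image in $\PSL_2(k_{j+1})$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Let $q=|k_j|$. The polynomials $\det\mathbf c_l$, $l\ne0$, are
  distinct and irreducible, and $\zeta\in\Xi_{i,i'}$ has odd order
  along $\det\mathbf c_l$ exactly when $l\in\{i,i'\}$. Since $q$ is
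  odd, the functions $\zeta^q-\zeta$ and $\zeta'-\zeta^{q^s}$, for
  $\zeta,\zeta'$ as in (1) and $s\ge0$, are all non-zero.

  Next let $w$ be a non-empty word in which consecutive indices differ
  and no $a$ is central. We claim that $w\ne\pm1$. Choose non-zero
  nilpotent matrices $e_i$ over $\overline{k_j}$ whose kernels are
  distinct lines, none of them fixed by a non-central element of
  $\SL_2(k_j)$. Substitute $\mathbf c_i=(1+Ye_0)^{-1}(1+Ye_i)$, with
  $Y$ an indeterminate. Then $w$ becomes conjugate to a product of
  matrices $(1+Ye_i)a(1-Ye_i)$. The leading coefficient $-e_iae_i$ of
  each is a non-zero multiple of $e_i$, and the product of these rank
  one matrices is non-zero. This proves the claim.

  Let $k_{j+1}$ have prime degree $d$ over $k_j$. It suffices to
  choose $c$ outside the zeros of the determinants, of the functions
  $\zeta^q-\zeta$, of the functions $\zeta'-\zeta^{q^s}$ with $0\le
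  s\le d/2$ (for both orders of the pair), and of one non-zero entry
  of each of $w-1$ and $w+1$ for the finitely many words in (2). After
  clearing denominators, this asks that a non-zero polynomial of
  degree $O(q^{d/2})$ not vanish at $c$. For large $d$ that degree is
  less than $|k_{j+1}|=q^d$, so $c$ exists.
\end{proof}

Make these choices for all $j$, and let $\F=\bigcup_jk_j$. Let
$\Sigma_j\subset n_j\Z$ be the set of finite sums $y=\sum_{l\ge
j}i_ln_l$ with $|i_l|\le m_l$. The digits $i_l$ are determined by $y$,
and we put $c(y)=\cdots c_{j+1,i_{j+1}}c_{j,i_j}$. We work in
$\SL_2(\F)^\Z\rtimes\langle t\rangle$, where $(t\gamma
t^{-1})(y)=\gamma(y-1)$. For $a\in\SL_2(k_j)$ define
$\lambda_j(a)\in\SL_2(\F)^\Z$ by
$$\lambda_j(a)(y)=\begin{cases}c(y)\,a\,c(y)^{-1}&y\in\Sigma_j,\\1&y\notin\Sigma_j.\end{cases}$$
Let $\lambda_j^y=t^y\lambda_jt^{-y}$, and let $\Lambda_j$ and
$\Lambda_j^y$ be the images of these homomorphisms. Then
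\begin{equation}\label{eq:refine}
  \lambda_j^y(a)=\prod_{|i|\le m_j}\lambda_{j+1}^{y+in_j}(c_{j,i}\,a\,c_{j,i}^{-1}).
\end{equation}
The groups $\Lambda_j^y$ with $|y|<n_j/2$ have disjoint supports. For
$r\le n_j/2$ define the direct products
$$W_j(r)=\prod_{|y|<r}\Lambda_j^y,\qquad W_j=W_j(n_j/2),\qquad H_j=W_j(n_j/2-2\sqrt{n_j}).$$
Note that $H_{j+1}=W_{j+1}(R_j-n_j^5)$. By~\eqref{eq:refine},
\begin{equation}\label{eq:nested}
  t^yW_jt^{-y}\subseteq W_{j+1}(R_j+|y|)\qquad\text{for }|y|\le n_j^5.
\end{equation}
So $N=\bigcup_jW_j$ is a locally finite group normalized by $t$. Let
$M=N\rtimes\langle t\rangle$, and let $\theta:M\to\Z$ be the
projection. Lengths in $M$ refer to the set
$\Lambda_0\cup\{t^{\pm1}\}$, which we will shortly see generates $M$.

Given $j$, say that $g\in M$ {\em covers} $y\in\Z$ if
$y+\theta(g)=p+in_j$ for integers $|p|<n_j/2-2\sqrt{n_j}$ and $|i|\le
m_j$.

\begin{lem}\label{lem:pair}
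  Let $g,g'\in M$ have length at most $n_j^4$. Suppose that both cover
  $y$, and that $|\theta(g)-\theta(g')|\ge n_j$. Then $g^{-1}H_jg$ and
  $g'^{-1}H_jg'$ lie in $W_{j+1}$, and
  $$\|P_{g^{-1}H_jg}P_{g'^{-1}H_jg'}\|\le\exp(-n_j^5)$$
  in every irreducible representation of $W_{j+1}$ that is non-trivial
  on $\Lambda_{j+1}^y$.
\end{lem}

\begin{proof}
  Write $g=t^{\theta(g)}\gamma$. Then $\gamma$ is a product of at most
  $n_j^4$ elements of groups $\Lambda_0^l\subseteq t^lW_jt^{-l}$ with
  $|l|\le n_j^4$. By~\eqref{eq:nested}, $\gamma$ and $g^{-1}H_jg$ lie
  in $W_{j+1}$. By~\eqref{eq:refine}, each coordinate
  $\gamma_l\in\SL_2(k_{j+1})$ of $\gamma$ in this direct product is
  the value at $c$ of a word of length at most $n_j^4$. The same holds
  for $g'=t^{\theta(g')}\gamma'$.

  Let $p,p'$ be the integers in the definition of covering, and
  consider the homomorphisms $\phi=g^{-1}\lambda_j^pg$ and
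  $\phi'=g'^{-1}\lambda_j^{p'}g'$. We have
  $p-\theta(g)=p'-\theta(g')+dn_j$ for an integer $d$, and $d\ne0$
  because $|p-p'|<n_j$. The coordinates in which both $\phi$ and
  $\phi'$ are non-trivial are
  $$y_i=p-\theta(g)+in_j,\qquad |i|,|i+d|\le m_j,$$
  and $y$ is one of them. Conjugation by $c_i^{-1}\gamma_{y_i}$ turns
  the $y_i$-coordinates of $\phi(a)$ and $\phi'(a)$ into $a$ and
  $z_iaz_i^{-1}$, where
  $$z_i=c_i^{-1}\gamma_{y_i}(\gamma'_{y_i})^{-1}c_{i+d}.$$
  Choose $a_0\in\SL_2(k_j)$ with $(z_ia_0)_{21}\ne0$ for all $i$. This
  is possible because each $i$ excludes at most one line for the first
  column of $a_0$, and $2m_j+1<|k_j|$. Let $U<\SL_2(k_j)$ be the upper
  unipotent subgroup. Conjugate the coordinate $y_i$ further, by the
  upper unipotent matrix that makes the upper left entry of $z_ia_0$
  vanish. In the coordinates $y_i$, the groups $\phi(U)$ and
  $\phi'(a_0Ua_0^{-1})$ now have the form of $u$ and $v$ in
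  Lemma~\ref{lem:angle}, with
  $$\zeta_i=-(z_ia_0)_{21}^2/\det(z_ia_0).$$
  This is the value of a function in $\Xi_{i,i+d}$. By
  Lemma~\ref{lem:generic}, the $\zeta_i$ are pairwise non-conjugate
  generators of $k_{j+1}$.

  Write the given representation as $\pi\otimes\pi'$, where $\pi$
  collects those coordinates $y_i$ on which it is non-trivial. In each
  tensor factor of $\pi'$, at least one of our two abelian groups acts
  trivially. So they are simultaneously diagonalizable in $\pi'$.
  Applying Lemma~\ref{lem:angle} for each joint eigenvector, we find
  that the product of their projections has norm at most
  $10|k_j|^{-1/12}\le\exp(-n_j^5)$. Enlarging the two groups does not
  increase this norm.
\end{proof}

Apply the lemma with $g=e$, $g'=t^{n_j}$ and $y=0$, and let $K$ be the
group generated by the two conjugates. Every irreducible
representation with a non-zero $K$-fixed vector is trivial on
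$\Lambda_{j+1}$. So $\Lambda_{j+1}$ acts trivially on
$\ell^2(W_{j+1}/K)$, and
$\Lambda_{j+1}\subseteq K\subseteq\langle\Lambda_j,t\rangle$. Hence
$\Lambda_0$ and $t$ generate $M$.

The groups of Theorem~\ref{thm:amenable} are
$$G^+=\{(g,g')\in M\times M:\ \theta(g)=-\theta(g')\},\qquad G=G^+\rtimes\Z/2\Z,$$
where $\Z/2\Z$ exchanges the coordinates. Both are amenable. On $G^+$
we put $\theta(g,g')=\theta(g)$, and we write $t$ for $(t,t^{-1})$ and
$K^2$ for $K\times K$. Lengths in $G^+$ refer to the finite generating
set $\Lambda_0^2\cup\{t^{\pm1}\}$.

Given $j$, call two integers {\em separated} if their difference has
absolute value at least $n_j$ and is at distance more than
$4\sqrt{n_j}$ from $n_j\Z$. A {\em separated triple} consists of three
elements of $G^+$ of length at most $n_j^4$ whose images under
$\theta$ are pairwise separated. Two separated triples {\em reach}
$r\le n_{j+1}/2$ if, for each integer $|y|<r$, all members $v$ of one
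of the triples satisfy $|y+\theta(v)|<R_j$.

\begin{prop}\label{prop:triples}
  Let $(v_1,v_2,v_3)$ and $(v_4,v_5,v_6)$ be separated triples that
  reach $r$. Let $K_1,\ldots,K_8$ be the groups $v^{-1}H_j^2v$ for
  $v=v_1,v_2,v_3,v_1,v_4,v_5,v_6,v_4$, and let $\Gamma=W_{j+1}(r)^2$.
  Then in every unitary representation of $W_{j+1}^2$,
  $$\|P_{K_8}\cdots P_{K_1}(1-P_\Gamma)\|\le\exp(-n_j^5).$$
\end{prop}

\begin{proof}
  We may take the representation to be irreducible and non-trivial on
  some $\Lambda_{j+1}^y$ with $|y|<r$. Since the definitions are
  symmetric under $(y,\theta)\mapsto(-y,-\theta)$, we may assume that
  this group lies in the first factor. Consider a triple with
  $|y+\theta(v)|<R_j$ for all its members. A member fails to cover $y$
  only if $y+\theta(v)$ is within $2\sqrt{n_j}$ of $n_j/2+n_j\Z$. By
  separation this happens for at most one member. The other two are
  adjacent somewhere in our list, and Lemma~\ref{lem:pair} applies to
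  them.
\end{proof}

\section{Centered measures}\label{sec:centered}

In this section $\mu$ is a generating measure on $G^+$ with finite
second moment and $\E\theta(g_1)=0$. Constants, and the meaning of
``large $j$'', depend only on $\mu$. The value of $C$ may change from
line to line.

\begin{prop}\label{prop:gap}
  $(G^+,\mu)$ has a stationary entropy gap.
\end{prop}

\begin{proof}
  Let $G^+\cc(X,\eta)$ be ergodic and stationary, with entropy $h$.
  Applying $\eta\ge\mu^n(g)g_*\eta$ to the generators gives
  $e^{-C|g|}\eta\le g_*\eta\le e^{C|g|}\eta$ for all $g$. So
  $h<\infty$, and for every finite subgroup $K$,
  \begin{equation}\label{eq:conjugate}
    D_{g^{-1}Kg}(x)\le D_K(gx)+C|g|.
  \end{equation}
  Let $T=T_j=n_j^3$ and $C_0=\E|g_1|+1$, and define
  $$A_j=\{x:D_{H_j^2}(x)\le T_j\},\qquad S_j(x)=\{g:\ |g|\le C_0T_j,\ gx\in A_j\}.$$

  \medskip\noindent{\em Step 1: expansion.} There is $C_1$ such that,
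  for large $j$, the following holds for all $x$ outside a set $E_j$
  of measure at most $e^{-T}$:
  \begin{equation}\label{eq:step}
    \begin{gathered}
      \text{if $S_j(x)$ contains two separated triples that reach $r$,}\\
      \text{then } D_{W_{j+1}(r)^2}(x)\le C_1T.
    \end{gathered}
  \end{equation}
  Indeed, by~\eqref{eq:conjugate} we have $D_{v^{-1}H_j^2v}(x)\le CT$
  for $v\in S_j(x)$. There are at most $e^{CT}$ choices for the two
  triples and the group $W_{j+1}(r)$. For each choice, apply
  Proposition~\ref{prop:triples} and Lemma~\ref{lem:density} with
  $L=(C+1)T$, noting that $27L\le n_j^5$ for large $j$. Take $E_j$ to
  be the union of the exceptional sets.

  \medskip\noindent{\em Step 2: finding triples.} The characteristic
  function of $\theta(g_1)$ has modulus $1$ at finitely many points of
  the circle, and modulus at most $\exp(-u^2/C)$ at distance $u$ from
  them. Fourier inversion gives
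  $$\PP(\theta(w_T)\equiv y\bmod n)\le C(n^{-1}+T^{-1/2})$$
  for all $n$ and $y$. Taking $n=n_j$ and $n=T$, we see that
  $\theta(w_T)$ fails to be separated from a given integer with
  probability at most $Cn_j^{-1/2}$. Also $\PP(|w_T|>C_0T)\le C/T$, by
  Chebyshev's inequality. Choosing elements one at a time, we obtain
  $C_2$ such that, for large $j$, every set of $\mu^T$-measure greater
  than $C_2n_j^{-1/2}$ contains a separated triple whose members have
  length at most $C_0T$.

  \medskip\noindent{\em Step 3: climbing the chain.} Let
  $p_j(x)=\mu^T(\{g:gx\in A_j\})$. By stationarity, $\int
  p_j\,d\eta=\eta(A_j)$. If $p_j(x)>C_2n_j^{-1/2}$ then $S_j(x)$
  contains a separated triple, and two copies of it reach $R_j-n_j^5$.
  If moreover $x\notin E_j$, then~\eqref{eq:step} gives $x\in
  A_{j+1}$, since $C_1T_j\le T_{j+1}$. So for large $j$,
  $$\eta(A_{j+1})\ge\eta(A_j)-C_2n_j^{-1/2}-e^{-T_j}.$$
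  Fix a large $j_0$ such that these losses, summed over $j\ge j_0$,
  are less than $0.01$.

  By Pinsker's inequality, $\|g_*\eta-\eta\|\le\sqrt{2h/\mu(g)}$ on
  the support of $\mu$. For a fixed finite subgroup $K$, it follows
  that $\|\eta_K-\eta\|\to0$ as $h\to0$, uniformly over all actions.
  Also $\eta(\{D_K>1\})\le2\|\eta_K-\eta\|$. Hence there is
  $\epsilon>0$, depending only on $\mu$, such that $h<\epsilon$
  implies $\eta(A_{j_0})\ge0.99$. Assume from now on that
  $h<\epsilon$. Then $\eta(A_j)\ge0.98$ for all $j\ge j_0$, and so
  $\eta(\{p_j>0.9\})\ge0.8$.

  By the central limit theorem there is $c>0$ such that each of the
  events $\theta(w_T)>c\sqrt T$ and $\theta(w_T)<-c\sqrt T$ has
  probability at least $0.4$ for large $j$. If $p_j(x)>0.9$, then by
  Step 2 the set $S_j(x)$ contains a separated triple of each kind.
  These two triples reach $R_j+c\sqrt T$. Thus, for large $j$, the
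  group $\Gamma_j=W_{j+1}(R_j+c\sqrt T)^2$ satisfies
  \begin{equation}\label{eq:spread}
    \eta(\{D_{\Gamma_j}\le C_1T\})\ge1/2.
  \end{equation}

  \medskip\noindent{\em Step 4: the entropy vanishes.} Fix an integer
  $\ell\ge1$ and let $w=w_{\ell T}$. Since $\mu$ has finite second
  moment, $\max_{n\le\ell T}|g_n|/\sqrt T\to0$ in probability. So by
  Donsker's theorem, the event that $|\theta(w_{n-1})|+|g_n|\le c\sqrt
  T/2$ for all $n\le\ell T$ has probability bounded away from zero as
  $j\to\infty$. On this event, \eqref{eq:nested} shows that $w\in
  t^y\Gamma_j$ for some $|y|\le c\sqrt T$. Then
  $w_*\eta_{\Gamma_j}=t^y_*\eta_{\Gamma_j}$, and so
  $$\log\frac{dw_*\eta}{d\eta}(wx)=D_{\Gamma_j}(x)+\log\frac{dt^y_*\eta_{\Gamma_j}}{d\eta}(wx).$$
  Let $x$ have law $\eta$ and be independent of the walk. Then $wx$
  also has law $\eta$. By Markov's inequality, the last term is at
  most $T$ for all $|y|\le c\sqrt T$, except with probability at most
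  $(2c\sqrt T+1)e^{-T}$. By~\eqref{eq:spread}, the left hand side is
  therefore at most $(C_1+1)T$ with probability bounded away from
  zero.

  On the other hand, Kakutani's random ergodic theorem
  (see~\cite{Fm02}), applied to the Radon--Nikodym cocycle, shows that
  the left hand side divided by $\ell T$ tends to $h$ in probability.
  Hence $h\le(C_1+1)/\ell$. As $\ell$ was arbitrary, $h=0$.
\end{proof}

\begin{prop}\label{prop:boundary}
  The Poisson boundary of $(G^+,\mu)$ is non-trivial.
\end{prop}

\begin{proof}
  The boundary does not change when we replace $\mu$ by
  $(\mu+\delta_e)/2$, or when we pass to the induced walk on the
  recurrent subgroup $\ker\theta=N^2$~\cite{Fu71}. Do both, and
  project to the first factor. We get a lazy generating walk on $N$,
  with steps $\gamma_1,\gamma_2,\ldots$. The return time $\tau$ to
  $\ker\theta$ has $\PP(\tau>n)\le Cn^{-1/2}$~\cite[\S32]{Sp76}.
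  Taking $n$ near $u^{2/3}$ and using Markov's inequality gives
  $\PP(|\gamma_1|>u)\le Cu^{-1/3}$. Hence $\E|\gamma_1|^{1/4}<\infty$.

  Let $\cL=\PSL_2(\F)$ and $\cL_j=\PSL_2(k_j)$. Evaluation at $0\in\Z$
  maps $N$ onto $\cL$. It suffices to show that the image $(f_s)$ of
  our walk has a non-trivial boundary.

  Let $\cF_j$ be the free product of the groups $c(y)\cL_jc(y)^{-1}$,
  $y\in\Sigma_j$. For $y'\in\Sigma_{j+1}$, the factors of $\cF_j$ with
  indices $y'+in_j$ are subgroups of the factor of $\cF_{j+1}$ with
  index $y'$. This gives compatible homomorphisms
  $\cF_j\to\cF_{j+1}\to\cL$. Take a reduced word in $\cF_j$ with at
  most $2s_{j+1}^5+2$ syllables, and cut it into maximal blocks on
  which $y'$ is constant. By Lemma~\ref{lem:generic}(2), the images of
  the blocks are the syllables of its image in $\cF_{j+1}$. If the
  word is non-empty, then by repeating this we arrive at a single
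  non-trivial syllable. So elements of $\cF_j$ with at most
  $s_{j+1}^5+1$ syllables have distinct images in $\cL$.

  Call an element of $\cF_j$ {\em short} if it has at most $s_{j+1}^5$
  syllables. For $f\in\cF_j$, let $\pr_j(f)$ be the first syllable of
  $f$ if it belongs to the factor $\cL_j$ of index $0$, and the
  identity otherwise. This map commutes with left multiplication by
  $\cL_j$. Since $\cL_j$ acts freely on $\cL$, there is an
  $\cL_j$-equivariant map $\Pi_j:\cL\to\cL_j$ that sends the image
  $\bar f$ of each short $f$ to $\pr_j(f)$. Looking at the first block
  of $f$, we see that
  \begin{equation}\label{eq:decode}
    \Pi_j\Pi_{j+1}(\bar f)=\pr_j(f)=\Pi_j(\bar f)\qquad\text{for short }f\in\cF_j.
  \end{equation}

  For each $\gamma\in N$, fix a lift of $\gamma(0)$ to $\cF_0$ with at
  most $|\gamma|$ syllables. This lifts $(f_s)$ to a random walk
  $(f_s^j)$ on each $\cF_j$. By Markov's inequality and subadditivity
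  of $u^{1/4}$, the elements $f_s^j$, $s\le s_{j+1}$, are all short,
  except with probability at most $Cs_{j+1}^{-1/4}$.

  We next show that $\pr_j(f_s^j)$ stabilizes. Choose a non-central
  $a\in\Lambda_0$, and non-central $a_1,a_2\in\Lambda_0^{-n_j}$ that
  are distinct modulo the center. Their values at $0$ lie in the
  factors of $\cF_j$ with indices $0$ and $n_j$. The commutators
  $\alpha_i=[a(0),a_i(0)]\in\cF_j$ generate a free group of rank two.
  This group meets no conjugate of $\cL_j$ non-trivially, so it acts
  freely on $\cL_j\backslash\cF_j$. Hence $(1+\alpha_1+\alpha_2)/3$
  acts on $\ell^2(\cL_j\backslash\cF_j)$ with norm equal to an
  absolute constant less than $1$.

  The elements $e,[a,a_1],[a,a_2]$ of $N$ have length at most $Cn_j$.
  By laziness, there is $r\le Cn_j$ such that each is reached in
  exactly $r$ steps, along a path of probability at least $e^{-Cn_j}$
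  whose steps have total length at most $Cn_j$. For large $j$ the
  lifts of these paths have short endpoints, which must then be
  $1,\alpha_1,\alpha_2$. So the $r$-step Markov operator on
  $\ell^2(\cL_j\backslash\cF_j)$ has norm at most $1-e^{-Cn_j}$, and
  $$\delta_s:=\sup_{f\in\cF_j}\PP(f_s^j\in\cL_jf)\le C\exp(-se^{-Cn_j}).$$
  Right multiplication by one syllable can change $\pr_j(f)$ only if
  $f\in\cL_j$. Therefore
  $$\PP\big(\pr_j(f_{s+1}^j)\ne\pr_j(f_s^j)\big)\le\E\min(1,|\gamma_1|\delta_s)\le C\delta_s^{1/4}.$$
  Since $s_j=2^{n_j^2}$, the sum of these bounds over large $j$ and
  $s\ge s_j$ is finite. By the Borel--Cantelli lemma
  and~\eqref{eq:decode}, almost surely
  $\Pi_j\Pi_{j+1}(f_{s_{j+1}})=\Pi_j(f_{s_j})$ for all but finitely
  many $j$. Hence
  $$\Phi=\lim_j\Pi_0\Pi_1\cdots\Pi_j(f_{s_j})\in\cL_0$$
  exists almost surely.

  A lazy generating walk with trivial boundary has a trivial tail
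  $\sigma$-algebra, and its laws are asymptotically left invariant in
  total variation~\cite{KV83}. The first property would make $\Phi$
  constant. By equivariance, the second would make $\Phi$ uniformly
  distributed on $\cL_0$. So the boundary is non-trivial.
\end{proof}

\section{Measures with drift}\label{sec:drift}

\begin{prop}\label{prop:drift}
  Let $\mu$ be a generating measure on $G^+$ with finite second moment
  and $\E\theta(g_1)\ne0$. Then $(G^+,\mu)$ has no stationary entropy
  gap.
\end{prop}

\begin{proof}
  Stationary actions of a quotient pull back with the same entropy.
  Projecting to one of the two coordinates, we may therefore work on
  $M$ and assume that $\E\theta(g_1)<0$.

  Let $y_j=\sum_{l<j}m_ln_l$. This is the largest element of
  $\Sigma_0$ below $n_j/2$, and $n_j/2-y_j\to\infty$. For $\gamma\in
  N$ and $y\in\Z$, put
  $$\gamma^*(y)=\lim_jc(y_j)^{-1}\gamma(y_j+y)c(y_j).$$
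  For $\gamma\in\Lambda_0$ this sequence is eventually constant,
  because $y_{j+1}+y$ is obtained from $y_j+y$ by appending the digit
  $m_j$, and $\gamma^*(y)=1$ when $y>0$. So the limit exists for all
  $\gamma\in N$, and $M$ acts on $\Z\times\SL_2(\F)$ by
  $$\gamma(y,a)=(y,\gamma^*(y)a),\qquad t(y,a)=(y+1,a).$$
  The set $S=\{(y,1):y>0\}$ is fixed by $\Lambda_0$ and differs from
  $tS$ by one point. Thus $b(g)=1_{gS}-1_S$ is a cocycle with
  $\psi(g)\le|g|$, and $\E\psi(w_n)\le n\E|g_1|$.

  Write $w_n=\gamma_nt^{\theta(w_n)}$. Then $w_nS$ is the graph of
  $\gamma_n^*$ over $y>\theta(w_n)$. The functions $\gamma_n^*$ and
  $\gamma_{n-1}^*$ agree to the right of $\theta(w_{n-1})+|g_n|$,
  which tends to $-\infty$ almost surely. So $w_nS$ converges
  pointwise to the graph $S_\infty$ of a function on $\Z$, and
  $w_n\psi$ converges to $F(g)=\langle1-2\cdot1_{S_\infty},b(g)\rangle$,
  a finite sum. For $\gamma\in N$,
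  $$(\gamma^{-1}F)(t^{-1})=F(\gamma t^{-1})-F(\gamma)=1-2\cdot1_{S_\infty}(0,\gamma^*(0)).$$
  If the law of $F$ were invariant, then all the points
  $(0,\gamma^*(0))$ would lie in $S_\infty$ with the same probability.
  This is impossible: exactly one of them lies in $S_\infty$, and
  there are infinitely many, since $\gamma\mapsto\gamma^*(0)$ is
  injective on each $\Lambda_j^{y_j}$. Proposition~\ref{prop:noise}
  now completes the proof.
\end{proof}

\section{Proof of main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:cocycle}]
  Apply Proposition~\ref{prop:noise} to the cocycle of
  Proposition~\ref{prop:harmonic}. Since $\nu$ is not invariant,
  $h_\mu(Z,\nu)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}]
  We use two known facts. First, by a theorem of Faraut and
  Harzallah~\cite[Section 2.11]{BHV}, the kernel $\log\cosh d$ is
  conditionally of negative type, with $d$ normalized as there. So
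  there is a cocycle with $\psi(g)=\log\cosh d(o,go)$. Second, $w_no$
  converges almost surely to a point $\omega$ of the limit set of $G$,
  and the limit set with the law of $\omega$ is the Poisson
  boundary~\cite{Ka00,KM99}.

  The triangle inequality gives $\E\psi(w_n)\le n\,\E d(o,g_1o)$.
  Furthermore, $(w_n\psi)(x)$ converges to $B_\omega(xo)$, where
  $B_\omega$ is the Busemann function that vanishes at $o$. If
  $\omega\ne\omega'$ are limit points and $x_no\to\omega$, then
  $B_\omega(x_no)-B_{\omega'}(x_no)\to-\infty$. So $F$ determines
  $\omega$, and $(Z,\nu)$ is the Poisson boundary.
  Proposition~\ref{prop:noise} gives $[0,h]\subseteq\Ent(G,\mu)$. The
  reverse inclusion holds because the Poisson boundary has maximal
  entropy among stationary actions~\cite{KV83}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amenable}]
  The statement about $G^+$ follows from Propositions~\ref{prop:gap}
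  and~\ref{prop:drift}. Let $\mu$ be a generating measure on $G$ with
  finite second moment. Let $\tau$ be the first return time to $G^+$,
  and let $\mu^+$ be the law of $w_\tau$. Then $\E\tau=2$ and $\tau$
  has an exponential tail. So $\mu^+$ is a generating measure on $G^+$
  with finite second moment, by Wald's identities.

  Extend $\theta$ to $G$ by $\theta(g\iota)=\theta(g)$, where $g\in
  G^+$ and $\iota$ exchanges the coordinates. Then
  $\theta(gg')=\theta(g)-\theta(g')$ whenever $g\notin G^+$. Hence
  $\theta(w_\tau)=\theta(g_1)-\sum_{n=2}^\tau\theta(g_n)$, which has
  mean $(2-\E\tau)\E\theta(g_1)=0$. Thus Section~\ref{sec:centered}
  applies to $\mu^+$. The pairs $(G,\mu)$ and $(G^+,\mu^+)$ have the
  same Poisson boundary~\cite{Fu71}, and it is non-trivial by
  Proposition~\ref{prop:boundary}.

  Let $G\cc(X,\eta)$ be ergodic and $\mu$-stationary, with entropy
  $h>0$. By the Abramov formula of~\cite{HLT}, it is
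  $\mu^+$-stationary with $\mu^+$-entropy $2h$. It has at most two
  $G^+$-ergodic components. If there are two, then they have equal
  measure, because a stationary measure on $G/G^+$ is uniform. So some
  component has $\mu^+$-entropy in $(0,4h]$. By
  Proposition~\ref{prop:gap}, $h$ is bounded below by a positive
  constant depending only on $\mu$.
\end{proof}

\appendix
\section{Two unipotent subgroups}\label{sec:appendix}

As in~\cite{SX,Ga02}, we compare a count of matrices in a congruence
subgroup with a lower bound on the dimensions of representations.

\begin{proof}[Proof of Lemma~\ref{lem:angle}]
  Let $f\in k[Y]$ be the product of the minimal polynomials of the
  $\zeta_i$, and let $\Delta=\deg f=r[k':k]\ge6$. Then
  $k[Y]/(f)\cong(k')^r$. Lift $u$ and $v$ to $\SL_2(k[Y])$ by writing
  $Y$ in place of $\zeta_i$, and call the resulting groups $U$ and
  $V$. A reduced word with $n$ syllables from $V$ is a matrix
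  polynomial of degree exactly $n$. So $U$ and $V$ generate their free
  product.

  Put $s=3\Delta$, and let $w=u(a_1)v(b_1)\cdots u(a_s)v(b_s)$, where
  the $a_i,b_i$ are independent and uniform in $k$. The cosets
  $U,\ u(a_1)V,\ u(a_1)v(b_1)U,\ldots$ perform a simple random walk on
  the $q$-regular Bass--Serre tree. If $g\in U*V$ has degree $n$, then
  $gU$ is at distance $2n$ from $U$. To end there, the walk must take
  $s+n$ of its $2s$ steps towards $gU$. Hence
  $$\PP(w=g)\le4^sq^{-s-n}.$$

  We now count the matrices $g\in\SL_2(k[Y])$ of degree $n\le s$ with
  $g\equiv1\bmod f$. If $n<\Delta$ then $g=1$. Otherwise there are at
  most $q^{n-\Delta+1}$ choices for $g_{11}$. Since
  $g_{11}g_{22}=1+g_{12}g_{21}\equiv1\bmod f^2$, there are then at
  most $q^{\Delta+1}$ choices for $g_{22}$. If $g_{11}g_{22}\ne1$,
  then $(g_{12},g_{21})$ is a factorization of a given non-zero
  polynomial of degree at most $2n$, and there are at most $4^nq$ of
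  these. If $g_{11}g_{22}=1$, then $g$ is triangular and unipotent,
  which leaves at most $2q^{n+1}$ matrices. Altogether there are at
  most $2\cdot4^sq^{n+3}$ matrices, and so
  $$\PP(w\equiv1\bmod f)\le2(s+1)16^sq^{3-s}\le64^sq^{3-s}.$$

  The formulas for $P$ and $Q$ define orthogonal projections in every
  unitary representation, and $\tr(PQ)^s=\tr(PQP)^s\ge\|PQ\|^{2s}$. In
  the regular representation this trace is at most
  $q^{3\Delta}\,\PP(w\equiv1\bmod f)$. By Frobenius' bound, every
  non-trivial irreducible representation of $\SL_2(k')$ has dimension
  at least $(|k'|-1)/2$. So $\pi$ occurs at least $(q/3)^\Delta$ times
  in the regular representation. Thus, in $\pi$,
  $$\|PQ\|^{6\Delta}\le3^\Delta64^{3\Delta}q^{3-\Delta}\le3^\Delta64^{3\Delta}q^{-\Delta/2},$$
  and $\|PQ\|\le8\cdot3^{1/6}q^{-1/12}\le10q^{-1/12}$.
\end{proof}

\end{document}
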